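# Fully-dynamic Genus Approximation in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a graph under edge insertions and deletions ceases to be planar, one would like to know how complicated a surface it needs. We give a deterministic algorithm that maintains the Euler genus $g$ of an arbitrary $n$-vertex graph within a constant factor, in amortized $2^{O(\sqrt{\log n\log\log n})}$ time per update. Neither the factor nor the time depends on $g$. On request, the algorithm outputs a graph with $O(g)$ edges and Euler genus exactly $g$. The closest published dynamic algorithms decide planarity [Holm, Rotenberg, 2020] or track the genus of a prescribed embedding [Eppstein, 2003].

## 1 Introduction

Planarity can be tested in linear time [HT74], and so can embeddability in any fixed surface [Moh99]. Finding the simplest surface that hosts a graph is NP-hard [Tho89, MT01], and approximating it has proved difficult. Chekuri and Sidiropoulos [CS13] embed a bounded-degree graph of Euler genus $g$ in a surface of Euler genus $(g\log n)^{O(1)}$. Kawarabayashi and Sidiropoulos extended this to all graphs, which gives a ratio of $n^{1-\Omega(1)}$ [KS15], and obtained a polylogarithmic ratio for bounded degree [KS19].

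For fully-dynamic graphs, attention has centred on the case $g=0$. The update time for planarity testing went from $O(n^{2/3})$ [GIS99] through $O(\sqrt n)$ [EGIS96] to the amortized $O(\log^3 n)$ of Holm and Rotenberg [HR20], against a lower bound of $\Omega(\log n)$ [PD06]. These algorithms do not estimate the genus of a non-planar graph. Eppstein [Epp03] maintains the genus of an embedding chosen by the user, which may be far from the best one.

In this paper we maintain a constant-factor approximation of the Euler genus of an arbitrary graph in subpolynomial time per update. There is no promise on the graph, and no embedding is supplied. We know of no previous algorithm for this task with sublinear update time.

The algorithm repeatedly replaces small planar pieces of the graph by smaller graphs that affect the Euler genus in exactly the same way. Replacement of this kind underlies the certificates of [GIS99, EGIS96] and meta-kernelization [BFL+16], whose dynamic version [BHJK25] applies to sparse graph classes. Stacking such reductions in levels is the method of dynamic vertex sparsifiers [CGH+20, FGPP24].

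The obstacle is recourse. If an update inside a piece changes its whole replacement, the number of changes grows from level to level as fast as the graph shrinks. Our main technical step is a lazy way of opening up a planar piece with only polylogarithmically many amortized changes. It rests on a topological fact: a face at logarithmic distance from the boundary of a 3-connected planar piece is a face of *every* optimal embedding of the whole graph. Related logarithmic bounds on nested cycles are used by Houdaigoui and Kawarabayashi to bound the size of excluded minors [HK25, HK26].

### 1.1 Keeping a small graph of the same genus

The sphere with $h$ handles and $c$ crosscaps has Euler genus $2h+c$. The **Euler genus** $\operatorname{eg}(G)$ of a graph is the least Euler genus of a surface in which it embeds.

Let $T$ be a set of vertices, called *terminals*. Graphs $P$ and $P'$ are **$T$-equivalent** if $\operatorname{eg}(P\cup X)=\operatorname{eg}(P'\cup X)$ for every graph $X$ that meets them only in $T$. We write $E(T)$ for the set of edges with both ends in $T$.

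**Results.** Let $n$ be the number of vertices of the dynamic graph $G$, which starts without edges.

**Theorem 1.** *There are a constant $C$ and a deterministic data structure that handles edge insertions and deletions in amortized $2^{O(\sqrt{\log n\log\log n})}$ time and maintains an integer $\hat g$ with*
$$\operatorname{eg}(G)\le \hat g\le C\operatorname{eg}(G).$$
*On request, in time $(\operatorname{eg}(G)+1)\,2^{O(\sqrt{\log n\log\log n})}$, it outputs a graph with $O(\operatorname{eg}(G))$ edges and the same Euler genus as $G$.*

In particular, $\hat g=0$ exactly when $G$ is planar. By trying all embeddings of the output graph, we obtain the *exact* Euler genus in time $2^{O(\sqrt{\log n\log\log n})}$ whenever it is $O(\sqrt{\log n/\log\log n})$. The theorem also approximates the non-orientable genus, which exceeds the Euler genus by at most one.

The data structure uses the following static subroutine. We call its output a *kernel*.

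**Theorem 2.** *There are a constant $c$ and a linear-time algorithm that, given a graph $H$ and terminals $T$, outputs a $T$-equivalent graph with at most $c(\operatorname{eg}(H)+|T|)$ edges.*

The algorithm contains a fixed finite table of replacements. We prove that this table exists, but we do not list it or estimate $c$ and $C$.

Both theorems rely on the recourse lemma below. A *part* is a planar graph with a designated set of *boundary* vertices. A *dissection* of $(P,T)$ is a list of edge-disjoint parts such that

- every non-boundary vertex of a part is a non-terminal and lies in no other part, and
- the union of the parts is $T$-equivalent to $P-E(T)$.

**Lemma 3.** *For every $k\ge2$ there is $\ell(k)=O(\log^{11}k)$ with the following property. Let $P$ be a connected planar graph in which up to $k$ vertices are made terminals, one at a time. In polynomial time per terminal, we can maintain a dissection whose parts have at most $\ell(k)$ boundary vertices each. The first $j$ terminals cause at most $j\,\ell(k)$ parts to be created.*

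Here a part that changes counts as a new part.

### 1.2 Article outline

Section 2 collects standard tools. Sections 3, 4 and 5 prove Lemma 3, Theorem 2 and Theorem 1, respectively. They use three facts about embeddings, Lemmas 4, 7 and 8, which are proved in Section 6.

## 2 Preliminaries

Loops, parallel edges and isolated vertices do not affect the Euler genus. We discard them unless we speak of a multigraph.

**Embeddings.** We represent an embedding $\Pi$ as a ribbon graph, with a disc for each vertex and a possibly twisted band for each edge. Its *faces* are its boundary circles. A *corner* is a passage of a face along a vertex disc. Capping the faces with discs gives a closed surface, possibly disconnected. Its Euler characteristic is $\chi(\Pi)=|V|-|E|+\#\text{faces}$, and its Euler genus is $\gamma(\Pi)=2\,\#\text{components}-\chi(\Pi)$.

An embedding of $H$ is *optimal* if $\gamma(\Pi)=\operatorname{eg}(H)$. We write $\Pi|J$ for the restriction to a subgraph $J$. The following facts are standard [MT01].

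- The Euler genus is minor-monotone, additive over components, and at most the number of edges.
- Inserting an edge or identifying two vertices raises it by at most 2.
- A ribbon graph lying in a surface of Euler genus $a$ has $\gamma\le a$.

**Bridges.** For $Z\subseteq V(H)$, a *$Z$-bridge* is either an edge with both ends in $Z$, or a component of $H-Z$ together with its edges to $Z$. The second kind is *proper*. The vertices of a bridge in $Z$ are its *attachments*, and its other vertices are *inner*.

A bridge is *trivial* if it has at most two attachments and is planar after they are joined by an edge. A trivial bridge with two attachments is equivalent to an edge, because it contains a path between them and can be drawn alongside such an edge. One with fewer attachments is equivalent to an edgeless graph.

By Euler's formula, a simple graph with $N$ vertices and Euler genus $g$ has at most $3(N+g)$ edges, and at most $2(N+g)$ if it is bipartite. Contracting the inner vertices of each bridge gives:

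> **(E)** At most $3(|Z|+g)$ pairs occur as the attachment set of a $Z$-bridge. The bridges with three or more attachments have at most $6(|Z|+g)$ attachments in total.

**Plane graphs.** The *vertex-face graph* of a plane graph has a *node* for each vertex and each face, and an edge for each incidence. All distances in this paper are measured in it. In a 3-connected plane graph, each face is bounded by an induced cycle whose removal leaves a connected graph, and two vertices lie on at most two common faces [MT01].

**Separators.** A planar graph with no $w\times w$ grid minor has treewidth $O(w)$ [RST94], and a decomposition of that width can be found in polynomial time [ST94]. Also in polynomial time, one can delete $O(N/\sqrt s)$ vertices of an $N$-vertex planar graph so that every component has at most $s$ vertices [LT80].

**3-blocks.** A vertex set $V$ is a *3-block* if every $V$-bridge has at most two attachments, and the attachment pairs form a 3-connected graph on $V$, its *skeleton*. Every connected graph has a tree decomposition in which adjacent bags share one or two vertices, and each bag is a 3-block or has at most three vertices [Tut66]. It can be computed in polynomial time.

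In a planar graph, the skeleton is a minor and hence planar. Moreover, every $V$-bridge is trivial, since the rest of the graph joins its attachments.

## 3 Analyzing the number of parts in the lazy splitting algorithm

This section proves Lemma 3. We first treat a 3-connected plane graph $Q$. The *depth* of a node is its distance to the nearest terminal.

**Lemma 4.** *For every $k\ge2$ there is $D=O(\log k)$ with the following property. Let $1\le|T|\le k$. Let $S$ be a connected spanning subgraph of $Q$ containing all edges of all faces of depth at most $D$. Then $S-E(T)$ and $Q-E(T)$ are $T$-equivalent.*

Fix a spanning tree of $Q$. From now on, $S$ consists of this tree and the edges of the faces of depth at most $D$. It only grows as terminals are added. Let $S^+$ be $S$ together with the node of each such face, joined to the vertices of that face. Both graphs are plane and connected.

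**Lemma 5.** *Let $R\in\{S,S^+\}$ and let $J$ be a subgraph of $R$. Let $B\subseteq V(J)$ contain every vertex of $J$ that is a terminal or is incident with an edge of $R$ outside $J$. Suppose $A\ge c_0D^2$, where $c_0$ is a suitable constant. Then in polynomial time we can add $O(D|B|/\sqrt A)$ vertices to $B$ so that every $B$-bridge of $J$ has at most $A$ attachments.*

*Proof.* We may assume $|B|>A$. We first show that $J$ has treewidth $O(D\sqrt{|B|})$. Otherwise a grid minor gives $|B|+1$ families of $D+2$ disjoint nested cycles of $J$, whose outermost cycles bound disjoint closed discs. One of these discs avoids $B$.

This disc contains no terminal. Indeed, $R$ is connected, so a terminal in the disc has a path to $J$ within the disc, and the first vertex of $J$ on that path is in $B$. Hence all nodes on the innermost cycle have depth at least $D+2$. But every cycle of $S^+$ has an edge outside the spanning tree, and so has a node of depth at most $D+1$. This is a contradiction.

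So for some $w=O(D)$ we can divide the edges of $J$ into two subgraphs that share at most $w\sqrt{|B|}$ vertices, each having at most $2|B|/3$ further vertices of $B$. Add the shared vertices to $B$ and recurse on both subgraphs, stopping when $|B|\le A$.

The count is that of Frederickson [Fre87]. Take $\sqrt A\ge16w$. We claim that if $b\ge\max(|B|,A/4)$, then at most $10w(2b/\sqrt A-\sqrt b)$ vertices are added. This quantity is nonnegative, which covers the base case. After a split, we may use bounds $b_1,b_2\in[b/4,3b/4]$ with $b\le b_1+b_2\le b+2w\sqrt b$. Then $\sqrt{b_1}+\sqrt{b_2}\ge1.36\sqrt b$, and the claim follows by induction. ∎

**The algorithm.** Let $A=c_1D^8$ for a large constant $c_1$. We maintain a growing set $Z\supseteq T$ such that every $Z$-bridge of $S$ has at most $A$ attachments. When the $t$-th terminal $u_t$ arrives:

1. Add $u_t$ to $Z$, and add the new edges to $S$.
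2. Call a $Z$-bridge *dirty* unless it was already a bridge with the same attachments. Let $B_t$ be the set of attachments of dirty bridges.
3. Apply Lemma 5 to the union of the dirty bridges and $B_t$, and put the added vertices in $Z$.

All bridges with the same attachment set form one part, with that set as its boundary. Edges of $E(T)$ are omitted. By Lemma 4 this is a dissection.

A single terminal can make many bridges dirty. The next lemma shows that this is rare.

**Lemma 6.** *After $j$ terminals, $\sum_{t\le j}|B_t|=O(D^{11}j)$.*

*Proof.* Let $T$, $Z$ and $S^+$ have their values after step $j$. For the analysis only, choose $Z^*\subseteq Z$ by keeping each vertex independently with probability $1/A$. Apply Lemma 5 to $J=S^+$ and $B=Z^*\cup T$, with $c_0D^2$ in place of $A$. This gives a set $Y\supseteq Z^*\cup T$ of size $O(|Z^*|+j)$ such that each $Y$-bridge of $S^+$ has $O(D^2)$ attachments.

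Let $V_t$ be the set of nodes whose depth strictly decreases at step $t$ to a value at most $D$. Every node lies in at most $D+1$ of these sets. Each $V_t$ is connected in $S^+$, since a shortest path from any of its nodes to $u_t$ stays in $V_t$.

Let $Y_t$ be the set of attachments of the $Y$-bridges that contain a node of $V_t$. Either $V_t$ lies among the inner vertices of one bridge, or each of these bridges has an attachment in $V_t$. By (E), only $O(D^2|Y|)$ pairs of nodes of $Y$ lie on a common bridge. Hence
$$\sum_t|Y_t|=O(D^2j+D^3|Y|)=O\big(D^3(|Z^*|+j)\big).\tag{1}$$

Call an end of an edge added at step $t$ *fresh*. Each fresh vertex is adjacent in $S^+$ to a face in $V_t$. So every path from a fresh vertex to $Y$ meets $Y_t$.

Now set aside $u_t$ and the attachments of the old bridge having $u_t$ as an inner vertex, if there is one. These are at most $A+1$ vertices. Every other vertex of $B_t$ is fresh, or is an attachment of an old bridge with a fresh inner vertex. Put each vertex of the first kind in a group by itself. Assign each remaining vertex to one such old bridge, and group these vertices by bridge.

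A group of size $s\le A$ meets $Z^*$ with probability at least $s/(2A)$. If it does, it provides a path from a fresh vertex to $Z^*$. This path is a single vertex, or runs through inner vertices of the group's bridge to a member of the group. Paths from different groups are disjoint, and each meets $Y_t$. Therefore
$$|B_t|\le A+1+2A\,\mathbb E|Y_t|.$$

Write $b=\sum_t|B_t|$. By (1), $b=O(D^3|Z|+AD^3j)$. By Lemma 5, $|Z|\le j+O(Db/\sqrt A)$. Thus
$$b\le O(D^4/\sqrt A)\,b+O(AD^3j),$$
with constants independent of $A$. For large $c_1$ the first term is at most $b/2$. ∎

The parts affected by the three steps have their boundaries among $B_t$ and the added vertices. By (E) there are $O(|B_t|)$ of them. Omitting the edges of $E(T)$ causes at most $3j$ further changes. This proves Lemma 3 for 3-connected graphs.

*Proof of Lemma 3.* Take the tree decomposition of Section 2, with bags $V_x$. Assign each vertex and edge of $P$ to a tree node whose bag contains it. Root the tree at the node of the first terminal. *Mark* the nodes of all terminals and their lowest common ancestors. Each terminal marks at most two nodes.

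Every component of unmarked nodes has one or two marked neighbours. If it has two, the edges assigned to it form a part. The boundary consists of the at most four vertices it shares with those two bags.

For a marked node $x$, let $P_x$ consist of the edges assigned to $x$ or to components whose only marked neighbour is $x$. Let $T_x$ consist of the terminals assigned to $x$ and the vertices that $V_x$ shares with adjacent bags in the direction of other marked nodes. Vertices of $P_x$ outside $T_x$ are non-terminals and have all their edges in $P_x$. The sets $T_x$ only grow, and $\sum_x|T_x|\le9j$.

If $|V_x|\le3$, then $P_x$ is a part with boundary $V_x$. Each new terminal changes $O(1)$ of the parts defined so far.

Otherwise $V_x$ is a 3-block with skeleton $Q_x$. The graph $P_x$ is a union of trivial $V_x$-bridges, and it includes all those with an attachment outside $T_x$. So $P_x-E(T)$ is equivalent to $Q_x-E(T_x)$ together with some edges of $Q_x$ inside $T_x$. We run the 3-connected algorithm on $(Q_x,T_x)$, with $9k$ in place of $k$, and make each extra edge a part. Since $P_x$ only shrinks, each extra edge is created once, and there are at most $3|T_x|$ of them.

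Finally, omit the edges of $E(T)$ from all parts that contain them. In total, $O(j\log^{11}k)$ parts are created, each with $O(\log^8k)$ boundary vertices. ∎

## 4 A Linear Kernel

We need two more facts from Section 6.

**Lemma 7.** *Let $H$ have Euler genus $g$, and let $Z\subseteq V(H)$. At most $g$ of the $Z$-bridges are non-planar. The non-trivial bridges have $O(|Z|+g)$ attachments in total.*

**Lemma 8.** *For each $b$ there is a least finite $\kappa(b)$ such that every planar graph with a set $T$ of at most $b$ terminals is $T$-equivalent to a graph with at most $\kappa(b)$ edges.*

Applying Lemma 3 to each component gives
$$\kappa(b)\le3b+b\,\ell(b)\,\kappa(\ell(b)).$$
Induction gives $\kappa(b)=O(b^2)$. Substituting this back yields
$$\kappa(b)=O\big(b\log^{33}(b+1)\big).\tag{2}$$

To find small pieces without knowing an embedding, we adapt the star-contraction method of [CHW08, LR15].

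**Lemma 9.** *Let $H$ have $m$ edges and Euler genus $g$, and let $\lambda\ge2$. In time $m\lambda^{O(1)}$ we can find a set $Z$ of $O(m/\lambda+\lambda^9g)$ vertices such that every $Z$-bridge has at most $\lambda^5$ edges.*

*Proof.* Put the at most $2m/\lambda$ vertices of degree above $\lambda$ in $Z$. We partition the other vertices into connected *clusters* of at most $s=\lambda^4$ vertices, starting with singletons. In the simple graph of clusters, weight each edge by the number of edges of $H$ it represents. Let $w$ be the total weight.

In one round, each cluster picks its heaviest edge, breaking ties by a fixed order. Let $\sigma$ be the sum, over the clusters, of the picked weights. The picked edges form a forest of weight at least $\sigma/2$, which contains disjoint stars of weight at least $\sigma/4$. Merge each star into one cluster, of at most $2\lambda^9$ vertices. Move each non-planar merged cluster into $Z$. Split each planar one back to size at most $s$ using [LT80], making the deleted vertices singletons. The splitting adds weight $O(m\lambda/\sqrt s)=O(m/\lambda)$.

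To bound $\sigma$ from below, repeatedly delete clusters with at most six neighbours. The deleted edges weigh at most $6\sigma$. What remains is a minor of $H$ with minimum degree at least seven, so it has at most $6g$ vertices. Hence $w\le6\sigma+6g\lambda^5$.

A round therefore leaves weight at most $\frac{23}{24}w+O(m/\lambda+g\lambda^5)$. After $O(\log\lambda)$ rounds the weight is $O(m/\lambda+g\lambda^5)$, and we add the ends of all edges between clusters to $Z$. The clusters moved into $Z$ were disjoint and non-planar, so there were at most $g$ of them. ∎

*Proof of Theorem 2.* Let $\lambda$ be a large constant. By Lemma 8 there is a finite table that gives, for each planar bridge with at most $\lambda^5$ edges and $b$ attachments, an equivalent graph with at most $\kappa(b)$ edges.

In one round, compute $Z$ by Lemma 9 and add $T$ to it. Replace each trivial bridge by an edge or by nothing, and each other planar bridge by its table entry. Then remove parallel edges. By (E), (2) and Lemma 7, the number of edges drops from $m$ to
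$$O\big((|Z|+g)\log^{33}\lambda\big)+g\lambda^5\le m/4+c'(g+|T|)$$
for a constant $c'$.

Repeat as long as edges remain and the round at least halves their number. If a round fails to do so, its input had at most $4c'(g+|T|)$ edges, and we output that input. Each round takes linear time, and the sizes decrease geometrically. ∎

## 5 Allowing insertions and deletions

Let $\lambda$ be an integer with $\log\lambda=\Theta(\sqrt{\log n\log\log n})$, and at least a large constant. The data structure is a stack of *levels*. Each level receives updates to a multigraph and stores its edge multiplicities. The first level receives the updates to $G$. Below, $H$ is the simple graph underlying the multigraph of a level.

A level works in *phases*. At the start of a phase it discards all higher levels. It then computes $m=|E(H)|$ and the number $k$ of edges in a kernel of $H$ without terminals. If $g_0$ is the Euler genus at that moment, then $g_0\le k\le cg_0$.

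**Top phases.** If $m\le\lambda^{10}(k+1)$, this is the highest level, and it reports $\hat g=2k$. A new phase starts as soon as it has received $\max(1,\lfloor k/(4c)\rfloor)$ updates.

**Inner phases.** Otherwise $g_0\le m/\lambda^{10}$, and the phase lasts $\lceil m/\lambda\rceil$ updates. Compute $Z$ by Lemma 9, and add to it all vertices of non-planar bridges. By Lemma 7, $|Z|=O(m/\lambda)$. All $Z$-bridges are now planar and have at most $\lambda^5$ edges. They are fixed for the phase.

The terminals of the phase are $Z$ and the ends of all edges updated so far. For each non-trivial bridge we run Lemma 3, first making its attachments terminals. A trivial proper bridge stays *asleep* until one of its inner vertices becomes a terminal, and is then treated in the same way. The next level receives the multigraph $H'$ consisting of

- the current edges of $H$ between terminals,
- one edge for each sleeping bridge with two attachments, and
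- a kernel of each current part, with the boundary of the part as terminals.

To update an edge $uv$, we first make $u$ and $v$ terminals and pass on the resulting changes to $H'$. We then pass on the change to $uv$, if it changes $H$.

*Proof of Theorem 1.* In an inner phase with terminal set $T$, every updated edge has both ends in $T$. So $H$ consists of its edges between terminals and the graphs $P-E(T)$ for the proper bridges $P$. In $H'$, each of the latter is replaced by an equivalent graph. Thus $\operatorname{eg}(H')=\operatorname{eg}(H)$. Once an update to $G$ has been processed, all levels have Euler genus $g=\operatorname{eg}(G)$.

The current top phase has received at most $k/(4c)\le g_0/4$ updates, so $g_0/2\le g\le3g_0/2$. This gives $g\le2k\le4cg$. The top graph has $O(\lambda^{10}(g+1))$ edges, and we answer a request by applying Theorem 2 to it.

For the running time, consider an inner phase. By Lemma 7, its instances of Lemma 3 receive $O(m/\lambda)$ terminals in total. They create $O(\log^{11}\lambda)$ parts per terminal, and each part has a kernel with $O(\log^{11}\lambda)$ edges. By (E), only $O(m/\lambda)$ pairs are ever joined by an edge between terminals or by a sleeping bridge.

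So for some $\alpha=O(\log^{22}\lambda)$, the phase passes on at most $\alpha m/\lambda$ updates, and the simple graph underlying $H'$ always has at most $\alpha m/\lambda\le m/\sqrt\lambda$ edges. In particular there are $L=O(\log n/\log\lambda)$ levels.

Apart from the work of higher levels, a phase takes time $(m+1)\lambda^{O(1)}\log n$. Let $M_i$ be the sum of $m$ over the inner phases of level $i$, and let $N_i$ be the sum of $m+1$ over its top phases. A completed inner phase receives at least $m/\lambda$ updates, and a completed top phase receives $\Omega((m+1)/\lambda^{10})$. During one phase of level $i$, all phases of level $i+1$ except the last are completed. Hence
$$M_{i+1}\le(\alpha+1)M_i,\qquad N_{i+1}=O(\alpha\lambda^{10})M_i.$$
After $q$ updates to $G$, the first level has $M_1+N_1=O(\lambda^{10}q)$. The amortized update time is therefore
$$\lambda^{O(1)}(\alpha+1)^L\log n=2^{O(\sqrt{\log n\log\log n})}.\qquad∎$$

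## 6 Properties of optimal embeddings

It remains to prove Lemmas 4, 7 and 8. This section uses only the preliminaries.

Let $\Pi$ embed $H$, and let $W$ be a connected vertex set. Remove the interior of the ribbon graph $\Pi|(H-W)$ from the closed surface of $\Pi$. Then $W$ lies in one remaining component $F$, and all other components are discs. The edges leaving $W$ end on the boundary of $F$, at places we call *feet*.

Suppose $F$ has Euler genus $a$ and $p$ boundary circles. These circles are the faces of $\Pi|(H-W)$ that carry feet. Suppose they belong to $q$ components of $H-W$. Adding Euler characteristics gives
$$\chi(\Pi)=\chi(\Pi|(H-W))+2-a-2p,\qquad \gamma(\Pi)=\gamma(\Pi|(H-W))+a+2(p-q).\tag{3}$$

### 6.1 Bridges

The next lemma iterates a standard re-embedding step.

**Lemma 10.** *Suppose a face of an embedding $\Pi$ of $X$ has $4j$ corners that alternate between distinct vertices $u$ and $v$. Then $\operatorname{eg}(X)\le\gamma(\Pi)-j$.*

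*Proof.* To *twist* at two corners of a vertex, cut its disc between them and reglue it with a reversal. This gives an embedding of the same graph, and changes the boundary only at those corners. Suppose both corners are on one face. If the face passes them in opposite directions around the disc, the twist splits the face in two. Otherwise the face stays whole, and one of its two arcs between the corners is reversed.

Take four successive corners $u_1,v_1,u_2,v_2$ of the alternation. If the pair at $u$ or the pair at $v$ is passed in opposite directions, one twist gains a face. If not, twist at $u_1,u_2$. This reverses the passage of $v_1$ relative to $v_2$, so a twist at $v_1,v_2$ now gains a face. The arc containing the other $4j-4$ corners is untouched, and we repeat. ∎

*Proof of Lemma 7.* Let $P$ be a proper bridge with inner vertices $W$, and suppose $\operatorname{eg}(H-W)=\operatorname{eg}(H)$. For an optimal $\Pi$, (3) shows that $a=0$, that $p=q$, and that $\Pi|(H-W)$ is optimal.

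So $F$ is a sphere with holes, and the feet of any one attachment lie on a single circle. By Lemma 10, feet of two attachments never alternate as $u,v,u,v$. We can thus cap the holes and join the feet of each attachment to a point without crossings. Hence $P$ is planar. If $P$ has exactly two attachments and they lie in one component of $H-W$, there is only one hole. We can then also join the two points, so $P$ is trivial.

Deleting the inner vertices of a non-planar bridge therefore lowers the Euler genus. Doing so repeatedly shows that there are at most $g$ such bridges. They include all non-trivial bridges with at most one attachment.

Next, keep one bridge for each attachment pair. Deleting any other non-trivial bridge with that pair also lowers the Euler genus, so there are at most $g$ of those. Now apply (E). ∎

*Proof of Lemma 8.* By Lemma 7, a planar graph has $O(b)$ non-trivial $T$-bridges. So it suffices to show that planar proper bridges $P$ with a given attachment set $T$, $|T|\le b$, fall into finitely many equivalence classes.

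A *socket* is a compact connected surface with finitely many disjoint boundary arcs, called *ports*, labelled by terminals. A bridge *fits* the socket if it can be drawn there without crossings, with each edge to a terminal ending on a port with that label.

Let $\Pi$ be optimal for $P\cup X$, where we may assume $T\subseteq V(X)$. Make $F$ a socket by covering each maximal sequence of consecutive feet of one terminal with a port. Clearly $P$ fits it. If $P'$ also fits it, shrink each port to one of its feet. This draws $P'\cup X$ in the surface of $\Pi$, so $\operatorname{eg}(P'\cup X)\le\operatorname{eg}(P\cup X)$.

Since $P$ is planar, $\gamma(\Pi)\le\operatorname{eg}(X)+2b$. By (3) and $q\le b$, we get $a\le2b$, $p\le2b$ and $\gamma(\Pi|X)\le\operatorname{eg}(X)+2b$. If a circle has $r\ge2$ ports, some ordered pair of labels occurs consecutively at least $r/b^2$ times. Lemma 10 then gives $r=O(b^3)$.

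Up to homeomorphism, finitely many sockets obey these bounds. Two planar bridges that fit the same ones among them are equivalent. ∎

### 6.2 Faces far from the terminals

**Lemma 11.** *For every $k\ge2$ there is an even $d=O(\log k)$ with the following property. Let $Q$ be a 3-connected plane graph with a set $T$ of at most $k$ terminals. Let $H=Q'\cup X$, where $Q'$ is a spanning subgraph of $Q$ and $X$ meets $Q$ only in $T$. Let $f_0$ be a face of $Q$ such that every vertex within distance $d$ of $f_0$ is a non-terminal and keeps all its edges in $Q'$. Then the cycle of $f_0$ is a face of every optimal embedding of $H$.*

*Proof.* Let $d=64i+4$, where $i$ is least with $(1+1/4000)^i>2k$. Fix an optimal $\Pi$, and let $\rho$ denote distance from $f_0$. On vertices $\rho$ is odd, and it differs by at most 2 across an edge.

A face of $Q$ with $\rho\le d-4$ is *bad* if its cycle is not a face of $\Pi$. A vertex is *bad* if it lies on a bad face. Let $N(f)$ be the connected set of vertices within distance 3 of the face $f$. Faces are *scattered* if their pairwise distances exceed 6, so that their sets $N(f)$ are disjoint.

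Let $\tau(j)$ be the largest number of scattered bad faces with $\rho\le j$. We show that $\tau\le2k$, and that $\tau$ grows exponentially if $f_0$ is bad.

**Step 1: bad faces cost genus.** *If an induced subgraph $J$ of $H$ contains $N(f)$ for $t$ scattered bad faces $f$, then deleting the vertices of these faces lowers $\gamma(\Pi|J)$ by at least $t$.*

Let $K$ be the cycle of one such face $f$. It is induced, and $Q-K$ is connected. So the face of $Q-K$ containing $f$ has a connected boundary. This boundary lies in $N(f)$ and contains all neighbours of $K$.

As $f$ is bad, $K$ is one-sided or has edges leaving on both sides. In the latter case, these edges are connected to each other outside $K$. Either way $K$ does not separate its surface, and cutting along it lowers the Euler genus. Repeating this for the other faces proves the claim.

Taking $J=H$ gives $t\le\operatorname{eg}(H)-\operatorname{eg}(X)\le2k$.

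**Step 2: re-embedding a connected set.** Let $W$ be a connected vertex set on which $\rho\le d-7$. A *run* is a maximal set of edges, consecutive in $Q$ around a bad vertex outside $W$, that all lead to $W$. *If there are $\beta$ runs, then $\gamma(\Pi|H[W])\le3\beta$.*

Define $a$ and $p$ as in (3). Since $\gamma(\Pi|H[W])\le a$, it suffices to bound $a$. For each run at a vertex $v$, move its edges to a new vertex, and join that vertex to $v$ by a *special* edge. This turns $Q$ into a plane graph $Q^*$, and $H$ into a graph $H^*$ that contracts to $H$. Let $W^*$ be $W$ together with the new vertices.

In the plane embedding of $Q^*$, the surface containing $W^*$ is a sphere with, say, $r$ holes. If $e$ edges and $\varphi$ faces of $Q^*$ meet $W^*$, then $|W^*|-e+\varphi=2-r$.

Consider a boundary arc between consecutive feet of non-special edges. These feet are at vertices that are not bad. So the arc belongs to a face of $Q$ that is also a face of $\Pi$, and it joins the same feet on a face of $\Pi|(H-W)$. The two faces at a non-special foot use different sides of its band. Consequently, a hole without special feet corresponds to a face of $\Pi|(H-W)$ with exactly the same feet. This gives $r\le p+\beta$.

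Define an embedding $\Pi^*$ of $H^*$ by using $\Pi$ on $H-W$ and the plane embedding on $W^*$. Attach each non-special edge at its old foot, twisted so that its sides continue the corresponding arcs. Attach each special edge at an old foot of its run.

All but $p$ faces of $\Pi|(H-W)$ survive. Each of the $\varphi$ faces that avoids the special edges is a face of $\Pi^*$, and there are at least $\varphi-2\beta$ of these. By (3),
$$\chi(\Pi^*)\ge\chi(\Pi|(H-W))-p+(2-r)-2\beta\ge\chi(\Pi)+a-3\beta.$$
Optimality of $\Pi$ gives $\chi(\Pi^*)\le\chi(\Pi)$, so $a\le3\beta$.

**Step 3: many bad faces force many paths.** Let $U$ be the union of $N(f)$ over all bad faces. Fix an odd $j$ with $1\le j\le d-67$. Let $\mu$ be the largest number of disjoint paths in $Q[U]$ from $\{\rho\le j\}$ to $\{\rho\ge j+60\}$. *Then $\tau(j-1)\le58\mu$.*

By Menger's theorem, a set $Z$ of $\mu$ vertices meets all such paths. Consider the components $W$ of $Q[U]-Z$ that meet $\{\rho\le j\}$. Step 2 applies to each of them, and their bad neighbours lie in $Z$.

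We count the runs of all these components. At most $\mu$ runs contain all edges at their vertex. Any other run ends clockwise at a corner between edges $vw$ and $vx$, where $v$ is bad, $w\in W$ and $x\notin W$. The face of $Q$ at this corner has all its vertices in $U$. Its boundary path from $w$ to $x$ that avoids $v$ leaves $W$, so it contains a second vertex of $Z$.

By (E), applied in the vertex-face graph, faces with at least three vertices of $Z$ have at most $6\mu$ corners at $Z$. Faces with exactly two involve at most $3\mu$ pairs, each on at most two faces, and so have at most $12\mu$ such corners. Thus there are at most $19\mu$ runs.

Take $\tau(j-1)$ scattered bad faces with $\rho\le j-1$. At most $\mu$ of the sets $N(f)$ meet $Z$, and each of the others lies in one of the components $W$. By Steps 1 and 2, there are at most $3\cdot19\mu$ of the latter.

**Step 4: many paths force more bad faces.** Let $t$ be the largest number of scattered bad faces with $j+17\le\rho\le j+63$. *Then $\mu\le67t$.*

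Each vertex of $U$ is within distance 3 of a bad face. So there are at most $t$ vertices of $U$ with $j+20\le\rho\le j+60$ at pairwise distance above 14. In particular, $t\ge1$ if $\mu\ge1$.

Call a component of $Q[\{\rho\ge j+40\}]$ *occupied* if it contains a vertex of $U$ with $\rho=j+60$. Two such vertices at distance at most 14 are in the same component. Hence at most $t$ components are occupied.

Shorten each of the $\mu$ paths so that it runs from the connected set $\{\rho\le j\}$ to an occupied component and meets these sets only at its ends. Contract each of these sets. The paths become the edges of a plane multigraph that is a star with $h\le t$ leaves. It has $\mu-h+1$ faces, so at most $2h$ of the $\mu$ corners at its centre lie in faces of length above two.

Around the centre, form $\lfloor\mu/17\rfloor$ disjoint blocks of 17 consecutive paths. In all but $2t$ blocks, every two consecutive paths bound a face of length two. In each such block, choose a vertex $x$ with $\rho(x)=j+20$ on the middle path.

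A path of length at most 14 from $x$ in the vertex-face graph avoids the contracted sets and visits at most seven further vertices. It therefore stays strictly between the outermost paths of the block. So the chosen vertices are at pairwise distance above 14. Thus $\lfloor\mu/17\rfloor\le3t$, which proves the claim.

**Conclusion of the proof.** The faces counted by $t$ are far from those counted by $\tau(j-1)$. Since $58\cdot67<4000$,
$$\tau(j+63)\ge\tau(j-1)+t\ge(1+1/4000)\,\tau(j-1).$$
If $f_0$ were bad, then $\tau(0)=1$ and $\tau(64i)>2k$, contrary to Step 1. ∎

*Proof of Lemma 4.* Let $D=2d+3$, with $d$ from Lemma 11. Fix $X$, and let $\Pi$ be optimal for $H=(S-E(T))\cup X$. Since $S\subseteq Q$, it suffices to show that the missing edges of $Q$ can be added without raising the Euler genus.

Call a vertex of $Q$ *middle* if its depth is $d+2$, and *deep* if its depth is larger. Deep vertices have only deep and middle neighbours. The *deep side* consists of the deep vertices and their edges.

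A face at a middle vertex has depth $d+1$ or $d+3$. By Lemma 11 it is a face of $\Pi$, and it is also a face of the plane embedding $\Pi_0$ of $S$. So $\Pi$ and $\Pi_0$ agree at the middle vertices, and we may exchange their deep sides. The exchange preserves all faces through middle vertices. Every other face lies entirely on the deep side or entirely off it.

The resulting embedding of $S$ cannot have more faces than $\Pi_0$. Hence the deep side of $\Pi_0$ has at least as many faces as that of $\Pi$, and the resulting embedding of $H$ is again optimal.

Each missing edge has deep ends and lies in a face of $\Pi_0$ that is not a face of $Q$. This face contains no middle vertex, so it lies on the deep side and is a face of the new embedding of $H$. We draw the missing edges in these faces as in $Q$. ∎

## 7 Conclusion

The Euler genus of an arbitrary fully-dynamic graph can be maintained within a constant factor in deterministic subpolynomial amortized time. The bound falls short of the polylogarithmic time known for planarity alone, because the recourse of Lemma 3 is multiplied across the levels. It is open whether polylogarithmic or worst-case update time is possible. Our algorithm also does not maintain an embedding, and it does not address the orientable genus.

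## References

- [BFL+16] H. Bodlaender, F. Fomin, D. Lokshtanov, E. Penninkx, S. Saurabh, D. Thilikos. (Meta) kernelization. *J. ACM*, 2016.
- [BHJK25] C. Bertram, D. Haun, M. V. Jensen, T. Korhonen. Dynamic meta-kernelization. arXiv:2511.03461.
- [CGH+20] L. Chen, G. Goranci, M. Henzinger, R. Peng, T. Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. *FOCS*, 2020.
- [CHW08] A. Czygrinow, M. Hańćkowiak, W. Wawrzyniak. Fast distributed approximations in planar graphs. *DISC*, 2008.
- [CS13] C. Chekuri, A. Sidiropoulos. Approximation algorithms for Euler genus and related problems. *FOCS*, 2013.
- [EGIS96] D. Eppstein, Z. Galil, G. Italiano, T. Spencer. Separator based sparsification I. *JCSS*, 1996.
- [Epp03] D. Eppstein. Dynamic generators of topologically embedded graphs. *SODA*, 2003.
- [FGPP24] A. Filtser, G. Goranci, N. Patel, M. Probst Gutenberg. Near-optimal (1+ε)-approximate fully-dynamic all-pairs shortest paths in planar graphs. *FOCS*, 2024.
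- [Fre87] G. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. *SIAM J. Comput.*, 1987.
- [GIS99] Z. Galil, G. Italiano, N. Sarnak. Fully dynamic planarity testing with applications. *J. ACM*, 1999.
- [HK25] S. Houdaigoui, K. Kawarabayashi. A quasi-polynomial bound for the minimal excluded minors for a surface. arXiv:2510.15212.
- [HK26] S. Houdaigoui, K. Kawarabayashi. An almost quadratic bound for the minimal excluded minors for a surface. arXiv:2604.02796.
- [HR20] J. Holm, E. Rotenberg. Fully-dynamic planarity testing in polylogarithmic time. *STOC*, 2020.
- [HT74] J. Hopcroft, R. Tarjan. Efficient planarity testing. *J. ACM*, 1974.
- [KS15] K. Kawarabayashi, A. Sidiropoulos. Beyond the Euler characteristic: approximating the genus of general graphs. *STOC*, 2015.
- [KS19] K. Kawarabayashi, A. Sidiropoulos. Polylogarithmic approximation for Euler genus on bounded degree graphs. *STOC*, 2019.
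- [LR15] R. Levi, D. Ron. A quasi-polynomial time partition oracle for graphs with an excluded minor. *ACM Trans. Algorithms*, 2015.
- [LT80] R. Lipton, R. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.*, 1980.
- [Moh99] B. Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. *SIAM J. Discrete Math.*, 1999.
- [MT01] B. Mohar, C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.
- [PD06] M. Pătraşcu, E. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM J. Comput.*, 2006.
- [RST94] N. Robertson, P. Seymour, R. Thomas. Quickly excluding a planar graph. *JCTB*, 1994.
- [ST94] P. Seymour, R. Thomas. Call routing and the ratcatcher. *Combinatorica*, 1994.
- [Tho89] C. Thomassen. The graph genus problem is NP-complete. *J. Algorithms*, 1989.
- [Tut66] W. Tutte. *Connectivity in Graphs*. University of Toronto Press, 1966.
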